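# Polynomial growth of the exceptional locus of a motivic local system

Claude

*Autonomous unpublished manuscript*

**Abstract.** Terenzi proved that the exceptional locus of a Nori motivic local system is a countable union of algebraic subvarieties. We prove that this union grows polynomially. All exceptional points and subvarieties of degree and logarithmic height at most $T$ lie in one subvariety of degree at most $T^C$, which is itself exceptional. There is no hypothesis on the weights, the monodromy, or the dimension of the base. The result follows from a specialization theorem for arbitrary $\ell$-adic local systems. We also show that the exceptional locus is contained in the Hodge locus, and we improve the Ellenberg–Lawrence–Venkatesh bound for integral points from subpolynomial to polylogarithmic.

## 1. Introduction

Let $M$ be a Nori motivic local system on a smooth connected complex variety $X$, with underlying local system $V$. For $x\in X(\mathbb C)$ there are algebraic groups
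$$G_x\subset G^\odot(M,x)\subset G(M,x)\subset \mathrm{GL}(V_x).$$
Here $G_x$ is the motivic Galois group of the stalk $M_x$, and $G(M,x)$ is the Tannaka group of $M$. The group $G^\odot(M,x)$ is the kernel of the action of $G(M,x)$ on the Artin objects of $\langle M\rangle^\otimes$. The *exceptional locus* is
$$\mathrm{EL}(M)=\{x\in X(\mathbb C): G_x\neq G^\odot(M,x)\}.$$

### 1.1. Previous results

The main theorem of Terenzi [Te] says that $\mathrm{EL}(M)$ is a countable union of proper closed subvarieties. If $X$ and $M$ are defined over $k$, the maximal ones are defined over $\bar k$ and are permuted by the Galois group. This extends work of André in the pure case [An2, Thm. 5.2]. Kreutz [Kr] proved an $\ell$-adic analogue. Countability alone does not exclude that every $\bar k$-point is exceptional. The following results limit the number of such points.

* Serre [Se, §10.6] showed that the rational points at which the image of an $\ell$-adic representation drops form a thin set. André [An2] applied this to pure motives.
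* Cadoret and Tamagawa [CT] proved that the dimension of the $\ell$-adic image drops at only finitely many points of each degree. They assume that the base is a **curve** and that the geometric monodromy has **perfect Lie algebra**. The analogue in higher dimension is conjectural [Ca].
* For **abelian schemes**, Masser [Ma2] proved that the points of degree at most $d$ and height at most $h$ with extra endomorphisms lie on a hypersurface of degree polynomial in $d$ and $h$. In [Ma1] he proved a similar result for Mordell–Weil groups.
* Baldi, Binyamini and Urbanik [BBU] proved that Hodge generic algebraic points are analytically dense in geometric families over $\bar{\mathbb Q}$, with density estimates when the base is a curve.

We prove an estimate of Masser's strength for every mixed motivic local system on a base of any dimension.

### 1.2. New results

Let $S\subset\mathbb P^\nu_{\mathbb Q}$ be an integral closed subscheme, and normalize its Chow form to have coprime integer coefficients. The *size* of $S$ is the maximum of $\deg S$ and the logarithms of the absolute values of these coefficients. The size of a point is the size of its closure. A closed point of degree $d$ and logarithmic height $h$ has size $O(d(h+1))$. The *degree* of a locally closed subvariety is the sum of the degrees of the closures of its components.

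Let $k\subset\mathbb C$ be finitely generated. Let $X$ be a smooth, geometrically connected, quasi-projective $k$-variety, and let $M$ be a motivic local system on $X$. Every motivic local system on a smooth connected quasi-projective complex variety descends to such data [Te, §1.2].

Fix a *model*: write $X$ as the generic fibre of a dominant morphism $\mathcal X\to\mathcal B$ of integral $\mathbb Q$-varieties with $\mathbb Q(\mathcal B)=k$, and fix an immersion $\mathcal X\subset\mathbb P^\nu_{\mathbb Q}$. This embeds $X$ in $\mathbb P^\nu_k$. The size of a point or irreducible subvariety of $X_{\mathbb C}$ is the size of the closure of its image in $\mathbb P^\nu_{\mathbb Q}$.

**Theorem A.** *There is a constant $C$, depending only on $M$ and the model, such that the following hold for all $T\ge2$.*

1. *There is a closed $k$-subvariety $E_T\subset X$ with*
$$\deg E_T\le T^C,\qquad E_T(\mathbb C)\subset\mathrm{EL}(M),$$
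*which contains every point and every irreducible subvariety of $\mathrm{EL}(M)$ of size at most $T$.*
2. *At most $T^C$ maximal irreducible subvarieties of $\mathrm{EL}(M)$ have size at most $T$.*
3. *The groups $G_x$, for $x\in X(\mathbb C)$ of size at most $T$, fall into at most $T^C$ classes under parallel transport.*

*Moreover $E_T\ne X$. Statements 1 and 2 also hold for the weight-splitting locus of $M$, for the splitting locus of a short exact sequence of motivic local systems on $X$, and for the locus where the fibres of a smooth projective family over $X$ have Picard number at least a given integer.*

Every point has finite size, so $\mathrm{EL}(M)=\bigcup_{T\in\mathbb Z_{\ge2}}E_T(\mathbb C)$. Thus Theorem A contains Terenzi's theorem, which our proof does not use. Over number fields it reads as follows.

**Corollary.** *If $k$ is a number field, the exceptional points of degree at most $d$ and height at most $h$ lie on a subvariety of degree at most $\max(2,d,h)^C$ contained in $\mathrm{EL}(M)$. If $X$ is a curve, there are at most $\max(2,d,h)^C$ such points.*

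Polynomial growth is the best possible general bound, and $C$ must depend on $M$ (Example 7.1).

Theorem A follows from a result that needs no geometric origin. Given a continuous representation $\rho$ of $\pi_1(X)$ and a connected $X$-scheme $S$, write $\Pi_S=\rho(\pi_1(S))$.

**Theorem B.** *Let $X\subset\mathbb P^\nu_{\mathbb Q}$ be smooth, connected and locally closed, and let $\rho:\pi_1(X)\to\mathrm{GL}_r(\mathbb Z_\ell)$ be continuous. There is a constant $C$ with the following property. For every $T\ge2$ there is a family $\mathscr Z_T$ of smooth connected locally closed subvarieties of $X$, of total degree at most $T^C$, such that every point $\xi$ of the scheme $X$ of size at most $T$ lies in some $Z\in\mathscr Z_T$ with*
$$[\Pi_Z:\Pi_\xi]\le T^C.$$

Terenzi leaves open both inclusions between $\mathrm{EL}(M)$ and the Hodge locus. We prove one of them. Let $H_x$ be the Zariski closure of the monodromy group of $V$, and let $H_x^0$ be its identity component.

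**Theorem C.** *Let $M$ be a motivic local system on a smooth connected complex variety.*

1. *We have $G^\odot(M,x)=H_x^0\,G_x$. Hence*
$$x\notin\mathrm{EL}(M)\iff H^0_x\subset G_x\iff\dim G_x=\dim G(M,x).$$
2. *The locus $\mathrm{EL}(M)$ is contained in the tensorial Hodge locus of $V$. Each maximal irreducible subvariety of $\mathrm{EL}(M)$ is special, that is, maximal among the irreducible subvarieties with its generic Mumford–Tate group.*

The method also applies to integral points.

**Theorem D.** *Let $\mathcal O$ be a ring of $S$-integers in a number field $k$. Let $\mathscr X$ be a smooth quasi-projective $\mathcal O$-scheme with connected generic fibre $X\subset\mathbb P^\nu_k$, and let $\rho:\pi_1(\mathscr X)\to\mathrm{GL}_r(\mathbb Z_\ell)$ be continuous. There is a constant $C$ such that, for all $T\ge2$, the points of $\mathscr X(\mathcal O)$ of logarithmic height at most $T$ are covered by smooth, geometrically connected, locally closed subvarieties with finite geometric monodromy, of total degree at most $T^C$.*

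In particular, there are at most $T^C$ such points if no positive-dimensional subvariety has finite geometric monodromy. For the cohomology of a smooth projective family, Ellenberg, Lawrence and Venkatesh [ELV] obtained $O_\varepsilon(e^{\varepsilon T})$ subvarieties; see also [BM]. Chiu [Ch] obtained a covering by polynomially many proper subvarieties under additional hypotheses, including a height comparison on twists of covers, which he verified for abelian varieties.

We do not compute the exponents $C$, and we do not prove the reverse inclusion in Theorem C(2).

### 1.3. Method

Points with small Galois image lift to étale covers, as in [Se] and [CT]. The use of covers of large degree, followed by induction on dimension, comes from [ELV]. The difficulty is that our covers vary with $T$, and we have no equations or height bounds for them.

Proposition 4.1 gives an estimate that depends on the cover only through its degree. Its proof uses the Schneider–Lang method in the form due to Bombieri [Bo] and Waldschmidt [Wa]. The degree of the auxiliary function tends to infinity, so all constants attached to the cover disappear except radii of convergence. These are controlled by an elementary case of a phenomenon studied by Dwork and Robba [DR]. The proof of Theorem C extends André's monodromy argument [An2, §5], using Jacobsen's exact sequence [Ja].

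## 2. Conventions and quoted tools

For a place $v$ of a number field $K$, the absolute value $|\cdot|_v$ extends a standard one on $\mathbb Q$, and $d_v=[K_v:\mathbb Q_v]/[K:\mathbb Q]$. Vectors carry the maximum norm, and $h(x)=\sum_v d_v\log^+|x|_v$. We use the basic properties of heights in [BG, Ch. 1]. The degree of a closed point is its degree over $\mathbb Q$.

If $k$ is a number field, we regard a subvariety of $\mathbb P^\nu_k$ as a quasi-projective $\mathbb Q$-variety using $\operatorname{Spec}k\subset\mathbb P^1_{\mathbb Q}$ and the Segre embedding. This changes heights by $O(1)$ and degrees by a bounded factor.

Throughout, $T\ge2$, so constant factors can be absorbed in $T^{O(1)}$. Implied constants and constants $c,c_0,c_1,\dots$ depend only on the fixed data. They never depend on $T$, or on the subvarieties, covers and points that vary with $T$.

We use four standard results.

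**(T1)** Locally closed subvarieties of projective space satisfy Bézout's inequality $\deg(A\cap B)\le\deg A\cdot\deg B$. A closed subvariety of degree $\delta$ is cut out set-theoretically by forms of degree at most $\delta$. See [He].

**(T2)** A subset of $\mathbb R^a$ defined by $b$ polynomial equations and strict inequalities of degree at most $T$ has at most $T^{c(a,b)}$ connected components [Mi].

**(T3)** (Waldschmidt–Skoda [Wa]; see also [ELS].) Suppose a nonzero polynomial of degree $e$ vanishes to order at least $s>0$ at every point of a finite set $\Xi\subset\mathbb C^n$. Then a nonzero polynomial of degree at most $ne/s$ vanishes on $\Xi$.

**(T4)** Let $\Gamma_r\subset\mathrm{GL}_r(\mathbb Z_\ell)$ be the kernel of reduction modulo $\ell$, or modulo $4$ if $\ell=2$. It is a pro-$\ell$ group, and each of its closed subgroups is topologically generated by $r^2$ elements [DDMS, Thms. 3.8 and 5.2].

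A proper closed subgroup of a pro-$\ell$ group lies in an open normal subgroup of index $\ell$. For $m=\ell^s$, this has three consequences.

* A closed subgroup of index at least $m$, possibly infinite, lies in an open subgroup of index exactly $m$.
* An open subgroup of index $m$ is reached by a chain of $s$ subgroups, each normal of index $\ell$ in the previous one.
* By (T4), a closed subgroup of $\Gamma_r$ has at most $m^{r^2}$ open subgroups of index $m$.

## 3. Charts and local estimates

In §§3–4, fix a connected affine $\mathbb Q$-variety $U$ and an étale morphism $\tau:U\to\mathbb A^g$. By [St, Tag 00U9], we may write
$$U=\{F_{g+1}=\dots=F_N=0\}\subset\mathbb A^N,\qquad\tau=(t_1,\dots,t_g).$$
Here $F_j\in\mathbb Z[t_1,\dots,t_N]$, and $\det(\partial F_i/\partial t_j)_{i,j>g}$ is nowhere zero on $U$.

A *chart* of dimension $n$ is given by a set $I\subset\{1,\dots,g\}$ with $|I|=n$ and by polynomials $F_j\in\mathbb Z[t_1,\dots,t_g]$ for $j\in\{1,\dots,g\}\setminus I$. With indices running over $\{1,\dots,N\}\setminus I$, put
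$$J=\det(\partial F_i/\partial t_j)_{i,j\notin I},\qquad W=\{F_j=0\text{ for }j\notin I,\ J\ne0\}\subset U.$$
We also call $W$ a chart. It has *complexity at most $T$* if the $F_j$ with $j\le g$ have degree at most $T$ and coefficients of absolute value at most $e^T$.

The projection $t_I:W\to\mathbb A^n$ is étale. Since the Jacobian matrix is block triangular, $W=\tau^{-1}(W^\flat)$ for a smooth locally closed $W^\flat\subset\mathbb A^g$. By (T1), a chart of complexity at most $T$ has degree $T^{O(1)}$, and hence $T^{O(1)}$ components. The variety $U$ itself is a chart.

### 3.1. Radii of convergence

For a place $v$, let $\mathbb C_v$ be the completed algebraic closure of $K_v$. Let $\mathcal A_{v,\epsilon}$ be the following Banach algebra of power series $\sum a_\alpha z^\alpha$ over $\mathbb C_v$ in $z=(z_i)_{i\in I}$.

* For finite $v$, we require $|a_\alpha|_v\epsilon^{|\alpha|}\to0$, and the norm is $\max_\alpha|a_\alpha|_v\epsilon^{|\alpha|}$.
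* For infinite $v$, the norm is $\sum_\alpha|a_\alpha|_v\epsilon^{|\alpha|}$, and we require it to be finite.

We write $\|\cdot\|_{v,\epsilon}$ for the norm.

**Lemma 3.1.** *Let $W$ be a chart of complexity at most $T$, let $K$ be a number field, and let $x\in W(K)$ satisfy $h(x)\le T$. Let $x+u(z)\in W(K[[z]])$ be the unique point with $u(0)=0$ and $u_I=z$. There are numbers $A_v\ge1$, almost all equal to $1$, with*
$$\sum_v d_v\log A_v=O(T^2)$$
*and the following property. Suppose that $\epsilon<A_v^{-2}$ if $v$ is finite, and that $\epsilon\le(8A_v^2)^{-1}$ if $v$ is infinite. Then $x+u\in W(\mathcal A_{v,\epsilon})$ and $\|u\|_{v,\epsilon}\le2A_v\epsilon$.*

*Proof.* Put $\Phi_i(u)=u_i$ for $i\in I$ and $\Phi_j(u)=F_j(x+u)$ for $j\notin I$. Then $\Phi(0)=0$ and $\det d\Phi(0)=J(x)$. After multiplication by $d\Phi(0)^{-1}$, the equation $\Phi(u)=(z,0)$ becomes
$$u=Q_1(z)+Q_2(u),$$
where $Q_1$ is linear and $Q_2$ has only terms of degree at least $2$. Put $Q_3(u)=J(x+u)/J(x)-1$. Let $A_v$ be the maximum of $1$ and the norms of $Q_1,Q_2,Q_3$ at radius $1$.

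These polynomials have $T^{O(1)}$ coefficients. Each has the form $P(x)/J(x)$, where $P\in\mathbb Z[t]$ has degree $O(T)$ and coefficients bounded by $e^{O(T)}$. Thus
$$A_v\le b_v\max(1,|x|_v)^{cT}\,|J(x)|_v^{-1},$$
with $b_v=1$ at finite places and $b_v=e^{cT}$ at infinite places. The product formula gives the bound on $\sum d_v\log A_v$.

Put $\delta=A_v\epsilon$ for finite $v$, and $\delta=2A_v\epsilon$ for infinite $v$. Consider the set of $u\in\mathcal A_{v,\epsilon}^N$ with $u(0)=0$ and $\|u\|\le\delta$. We have $\|Q_1\|\le A_v\epsilon$ and $\|Q_2(u)\|\le A_v\delta^2$, so the map $u\mapsto Q_1+Q_2(u)$ preserves this set. Its Lipschitz constant is at most $A_v\delta<1$ for finite $v$, and at most $2A_v\delta\le1/2$ for infinite $v$. Its fixed point is the formal solution. Finally $\|Q_3(u)\|\le A_v\delta<1$, so $J(x+u)$ is invertible. ∎

**Lemma 3.2.** *Let $v$ be finite and let $\epsilon\in|\mathbb C_v^\times|$. Every $\mathbb Z/\ell$-torsor over $\operatorname{Spec}\mathcal A_{v,\epsilon}$ becomes trivial over $\mathcal A_{v,\epsilon'}$, where $\epsilon'=\epsilon|\ell|_v^2$.*

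*Proof.* The Tate algebra $\mathcal A_{v,\epsilon}$ is factorial. Its units have the form $a(1+b)$ with $a\in\mathbb C_v^\times$, $b(0)=0$ and $\|b\|_{v,\epsilon}<1$ [BGR, §§5.1.3, 5.2.6]. By Kummer theory, the torsor is obtained by adjoining an $\ell$-th root of some such $1+b$. Since $b(0)=0$, we have $\|b\|_{v,\epsilon'}<|\ell|_v^2$. Also $\bigl|\binom{1/\ell}{j}\bigr|_v\le|\ell|_v^{-2j}$. So the binomial series for $(1+b)^{1/\ell}$ converges in $\mathcal A_{v,\epsilon'}$. ∎

### 3.2. Covering the complex points

**Lemma 3.3.** *For each $T$ there are $T^{O(1)}$ open sets $B\subset U(\mathbb C)$, called boxes, each with a biholomorphism $q$ onto the open unit polydisc, such that the following hold. Write $\frac12B=\{|q|\le\frac12\}$.*

* *(a) We have $|t|\le e^{cT}$ on each box.*
* *(b) If $x\in U(\mathbb C)$ and $|x|\le e^T$, some box $B$ is **adapted** to $x$: every path in $U(\mathbb C)$ starting at $x$, of Euclidean length at most $e^{-cT}$, stays in $\frac12B$.*
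* *(c) Let $W$ be a chart of dimension $n$ and complexity at most $T$. Then $W(\mathbb C)\cap B$ has $T^{O(1)}$ connected components. For all sufficiently large $L$, the polynomials in $q$ of degree at most $L$ restrict to a space of functions on $W(\mathbb C)\cap B$ of dimension at most $T^{O(1)}L^n$.*

*Proof.* Choose a smooth projective compactification $\bar U$ of $U_{\mathbb C}$, with simple normal crossings boundary, such that $U_{\mathbb C}\subset\mathbb A^N$ extends to a morphism $\bar U\to\mathbb P^N$. Since $U$ is closed in $\mathbb A^N$, the boundary is the preimage of the hyperplane at infinity.

Each point of $\bar U$ has an affine neighbourhood $U'$, regular functions $w_1,\dots,w_g$ on $U'$ vanishing at the point, and an analytic neighbourhood $\Omega\subset U'(\mathbb C)$ with two properties. The map $w$ identifies $\Omega$ with $\{|w|<5\}$, and the boundary in $\Omega$ is $w_1\cdots w_a=0$ for some $a\ge0$. Fix finitely many such data so that the sets $\Omega\cap\{|w|<1\}$ cover $\bar U(\mathbb C)$.

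On $\Omega\cap\{|w|\le4\}$ we have
$$\max(1,|t|)^{-1}\asymp\prod_{i\le a}|w_i|^{e_i},\qquad e_i\ge1.\tag{1}$$
So a point $x\in\Omega$ with $|w(x)|<1$ and $|x|\le e^T$ satisfies $|w_i(x)|\ge e^{-c'T}$ for all $i\le a$. Cover the annulus $e^{-c'T}\le|w|\le1$ by $O(T)$ discs $|w-\zeta|<|\zeta|/8$ with centres in the annulus. For each choice of centres $\zeta_1,\dots,\zeta_a$, put
$$q_i=2(w_i-\zeta_i)/\zeta_i\quad(i\le a),\qquad q_i=w_i/4\quad(i>a),\qquad B=\Omega\cap\{|q|<1\}.$$
This gives $O(T^g)$ boxes, and (a) follows from (1).

Every $x$ as in (b) satisfies $|q(x)|<1/4$ for some box $B$. Since $\tau$ is étale, $dw_i=\sum_{j\le g}\phi_{ij}\,dt_j$, where the $\phi_{ij}$ are meromorphic on $\Omega$ with poles only along the boundary. Hence $|dq|\le e^{O(T)}|dt|$ on $B$, which gives (b).

For (c), fix a closed embedding of $U'\cap U_{\mathbb C}$ in an affine space whose coordinates include $t$ and $w$. There $W_{\mathbb C}\cap U'$ is defined by $O(1)$ equations and one inequation, all of degree $O(T)$. The box $B$ is relatively compact in $\Omega$, so it is open and closed in the subset $\{|q|<1\}$ of $U'(\mathbb C)\cap U(\mathbb C)$. The bound on components now follows from (T2). By (T1), the closure of $W_{\mathbb C}\cap U'$ has degree $T^{O(1)}$. Since $q$ is affine-linear in $w$, the Hilbert polynomial of this closure gives the last assertion. ∎

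## 4. The key estimate

**Proposition 4.1.** *There is a constant $c_0>0$ with the following property. Let $\Gamma$ be a pro-$\ell$ group and let $\rho:\pi_1(U)\to\Gamma$ be continuous. Let $Z$ be a connected component of a chart $W$ of dimension $n\ge1$ and complexity at most $T$. Let $m$ be the least power of $\ell$ with $m\ge T^{c_0}$, and let $\Pi'\subset\Pi_Z$ be an open subgroup of index $m$.*

*Let $\Xi$ be the set of closed points $x\in Z$, of degree and height at most $T$, for which $\Pi_x$ is conjugate in $\Pi_Z$ to a subgroup of $\Pi'$. Then $\Xi$ is covered by $T^{O(1)}$ charts of dimension $n-1$ and complexity $T^{O(1)}$. All constants depend only on $\ell$ and the presentation of $U$.*

*Proof.* The set $\Xi$ is finite by Northcott's theorem. We choose $c_0$ in Step 2.

**Step 1: reduction to one sheet.** Let $Y\to Z$ be the connected étale cover of degree $m$ defined by $\Pi'$. It is a tower of $\mathbb Z/\ell$-torsors, and each $x\in\Xi$ lifts to a point $y\in Y(\mathbb Q(x))$.

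Choose an open normal subgroup $\Gamma'\subset\Gamma$ with $\Gamma'\cap\Pi_Z\subset\Pi'$. Let $\pi:\tilde U\to U$ be the finite étale cover with fibre $\Gamma/\Pi'\Gamma'$. Since $\Pi_Z\cap\Pi'\Gamma'=\Pi'$, the variety $Y$ is a connected component of $\pi^{-1}(Z)$. We need no bound for the degree of $\pi$.

For each $x\in\Xi$, choose an embedding $\mathbb Q(x)\subset\mathbb C$ with $|x|\le e^T$. Such an embedding exists because $h(x)\le T$. Choose a box $B$ adapted to $x$. Since $B$ is simply connected, $\pi^{-1}(B)$ is a disjoint union of sheets isomorphic to $B$. Let $\tilde B$ be the sheet containing $y$.

Over each connected component of $Z(\mathbb C)\cap B$, exactly $m$ sheets meet $Y(\mathbb C)$. By Lemma 3.3, at most $mT^{O(1)}$ pairs $(B,\tilde B)$ occur. Fix one pair, and let $\Xi'\subset\Xi$ be the set of points assigned to it. We identify $\tilde B$ with $B$.

**Step 2: an auxiliary function.** Put $m'=[\mathbb Q(Y):\mathbb Q(t_I)]$. By (T1), $m\le m'\le mT^{O(1)}$. The variety $Y$ is locally closed in the affine variety $\tilde U$, so the image of $\mathcal O(\tilde U)$ spans $\mathbb Q(Y)$ over $\mathbb Q(t_I)$. Choose $\theta_1,\dots,\theta_m\in\mathcal O(\tilde U)$ whose restrictions to $Y$ are linearly independent over $\mathbb Q(t_I)$. After multiplying them by a nonzero element of $\mathbb Z[t_I]$, we may assume that these restrictions are integral over $\mathbb Z[t_I]$.

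Let $D$ be an integer tending to infinity while everything else stays fixed. In the notation $O_*(\cdot)$, the implied constant may depend on everything except $D$. Consider the functions
$$f=\sum_{j=1}^mP_j(t_I)\,\theta_j,\tag{2}$$
where $P_j\in\mathbb Z[t_I]$ has degree less than $D$ in each variable and coefficients of absolute value at most $e^D$. The $\theta_j$ are bounded on the relatively compact set $\tilde B$. By Lemma 3.3(a), for large $D$ we have
$$|f|\le R:=e^{c_1TD}\quad\text{on }\tilde B.$$

Put $\lambda=\lceil c_2T^2\rceil$ and $L=\lambda D$. The constant $c_2$ will be chosen in Step 3, in terms of $c_1$ and $g$ only. Expand $f$ on $\tilde B$ in powers of $q$. By Cauchy's inequality, its homogeneous part of degree $e$ is bounded by $2^{-e}R$ on $\frac12B$. So on $\frac12B$, the truncation of $f$ in degree $L$ is bounded by $2R$, and the remainder is bounded by $2^{-L}R$.

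Restrict the truncations to $W(\mathbb C)\cap\frac12B$ and use the supremum norm. By Lemma 3.3(c), they lie in a real normed space of dimension $\mu\le T^{c_3}L^n$. For large $D$, the ball of radius $2R$ in this space is covered by at most
$$(1+2^{L+2})^\mu\le e^{L\mu}\le\exp\bigl(T^{c_3}\lambda^{n+1}D^{n+1}\bigr)$$
balls of radius $2^{-L}R$.

Choose $c_0$ so that $T^{c_0}\ge T^{c_3}\lambda^{g+1}$ for all $T\ge2$. There are more than $\exp(mD^{n+1})$ tuples $(P_j)$ with coefficients in $[0,e^D]$. So two of them have truncations in the same small ball. Their difference gives a function $f$ of the form (2), nonzero on $Y$, with
$$|f|\le2^{2-L}R\quad\text{on the part of }\tilde B\text{ above }W(\mathbb C)\cap\tfrac12B.\tag{3}$$

**Step 3: the function vanishes to high order.** Let $x\in\Xi'$, let $y$ be its lift, and put $K=\mathbb Q(x)$. Let $v_0$ be the place given by the chosen embedding, so that $d_{v_0}\ge1/T$.

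Since $t_I:Y\to\mathbb A^n$ is étale, the point $x+u(z)$ of Lemma 3.1 lifts uniquely to a point $\hat y\in Y(K[[z]])$ with $\hat y(0)=y$. As $Y$ is integral, the series $f(\hat y)=\sum f_\alpha z^\alpha$ is nonzero. Fix $\alpha$ with $f_\alpha\ne0$ and $|\alpha|$ minimal. We bound $f_\alpha\in K$ at every place.

*Finite places.* Put $\epsilon_v=A_v^{-2}|m|_v^2$, and let $\epsilon<\epsilon_v$ belong to $|\mathbb C_v^\times|$. Apply Lemma 3.1, and then apply Lemma 3.2 at each step of the tower $Y\to Z$. This shows that $\hat y\in Y(\mathcal A_{v,\epsilon})$.

The norm on $\mathcal A_{v,\epsilon}$ is multiplicative, and each $\theta_j|_Y$ satisfies a monic equation over $\mathbb Z[t_I]$. Hence $\|\theta_j(\hat y)\|_{v,\epsilon}\le\max(1,|x|_v)^b$, where $b$ is independent of $v$ and $D$. Letting $\epsilon\to\epsilon_v$, we obtain
$$|f_\alpha|_v\le\max(1,|x|_v)^{nD+b}\,\epsilon_v^{-|\alpha|}.$$

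*Infinite places $v\ne v_0$.* Put $\epsilon_v=(16A_v^2)^{-1}$. By Lemma 3.1, $x+u$ maps the polydisc of radius $2\epsilon_v$ holomorphically into $Z(\mathbb C)$. This map lifts to $Y(\mathbb C)$, and the $\theta_j$ are bounded on the lift of the closed polydisc of radius $\epsilon_v$. Cauchy's inequality gives
$$|f_\alpha|_v\le O_*(D^n)\,e^D\bigl(2\max(1,|x|_v)\bigr)^{nD}\epsilon_v^{-|\alpha|}.$$

*The place $v_0$.* Put $\epsilon_{v_0}=e^{-c_4T}A_{v_0}^{-2}$, with $c_4$ large. For $|z|\le\epsilon_{v_0}$, the path $s\mapsto x+u(sz)$, $0\le s\le1$, has length at most
$$N\|u\|_{v_0,\epsilon_{v_0}}\le2Ne^{-c_4T}.$$
Since $B$ is adapted to $x$, this path stays in $W(\mathbb C)\cap\frac12B$. Its lift starting at $y$ stays in $\tilde B$. By (3) and Cauchy's inequality,
$$|f_\alpha|_{v_0}\le2^{2-L}R\,\epsilon_{v_0}^{-|\alpha|}.$$

By Lemma 3.1, the radii satisfy
$$\sum_vd_v\log(1/\epsilon_v)\le\mathcal E:=c_5T^2+2\log m.$$
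The product formula for $f_\alpha$, together with $h(x)\le T$ and $d_{v_0}\ge1/T$, now gives
$$0\le-\frac{\lambda D\log2}{T}+(c_1+n)TD+(n+1)D+|\alpha|\,\mathcal E+O_*(\log D).$$
Take $c_2=2(c_1+2g+3)$. Then, for all large $D$ and all $x\in\Xi'$,
$$\operatorname{ord}f(\hat y)=|\alpha|\ge D/\mathcal E.\tag{4}$$

**Step 4: taking the norm.** Let $\mathcal N$ be the norm of $f|_Y$ from $\mathbb Q(Y)$ to $\mathbb Q(t_I)$. It is a nonzero element of $\mathbb Q[t_I]$. It is given by a form of degree $m'$ in $P_1,\dots,P_m$ whose coefficients are polynomials independent of $D$. Hence
$$\deg\mathcal N\le nm'D+O_*(1).$$
The quotient $\mathcal N/f$ is integral over $\mathbb Q[t_I]$, so it is regular on the normal variety $Y$. By (4), $\mathcal N$ vanishes to order at least $D/\mathcal E$ at $x_I$ for each $x\in\Xi'$. Since $\mathcal N$ has rational coefficients, the same holds at all conjugates of these points.

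Apply (T3) and let $D\to\infty$. We find a nonzero polynomial in $t_I$ of degree at most $n^2m'\mathcal E$ that vanishes on this Galois-stable set. It can therefore be chosen with rational coefficients.

Multiply these polynomials over all pairs $(B,\tilde B)$. Since $m\le\ell T^{c_0}$, we obtain a nonzero $P\in\mathbb Q[t_I]$ of degree at most $E=T^{O(1)}$ that vanishes on $\Xi$.

**Step 5: the new charts.** Among all such $P$, choose one with the fewest monomials, say $s$ of them. Then $s\le(E+1)^n$. Consider the $\bar{\mathbb Q}$-space of polynomials supported on these monomials and vanishing at the geometric points of $\Xi$. It is defined over $\mathbb Q$, so by minimality it is a line.

The coefficient vector of $P$ is thus proportional to the vector of maximal minors of an $(s-1)\times s$ matrix of monomials evaluated at such points. Its projective height is at most $sET+\log s!=T^{O(1)}$. Scale $P$ to have coprime integer coefficients. They are then bounded by $\exp(T^{O(1)})$.

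For $x\in\Xi$, let $e\ge1$ be the order of vanishing of $P$ at $x_I$. There are a multi-index $\beta$ with $|\beta|=e-1$ and an index $i\in I$ such that
$$\partial^\beta P(x)=0,\qquad\partial_i\partial^\beta P(x)\ne0.$$
Replace $I$ by $I\setminus\{i\}$ and add the equation $F_i=\partial^\beta P$. Since $F_i$ involves only $t_I$, the new Jacobian determinant is $J\cdot\partial_iF_i$. So $x$ lies in the new chart. There are $T^{O(1)}$ pairs $(\beta,i)$, and each new chart has complexity $T^{O(1)}$. ∎

## 5. Proof of Theorem B

### 5.1. Closed points of $U$

Let $\rho:\pi_1(U)\to\Gamma_r$ be continuous. We prove the following by induction on $n$.

> Let $W$ be a chart of dimension $n$ and complexity at most $T$. There are $T^{O(1)}$ charts of complexity $T^{O(1)}$ such that every closed point $x\in W$ of degree and height at most $T$ lies in a component $Z$ of one of them with $[\Pi_Z:\Pi_x]\le T^{O(1)}$.

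If $n=0$, then $Z=x$ works. Let $n\ge1$, and take $m$ as in Proposition 4.1. Let $Z$ be the component of $W$ containing $x$. If $[\Pi_Z:\Pi_x]<m$, the chart $W$ itself serves for $x$.

Otherwise $\Pi_x$ lies in an open subgroup $\Pi'\subset\Pi_Z$ of index $m$. There are $T^{O(1)}$ choices of $Z$, and for each of them at most $m^{r^2}=T^{O(1)}$ choices of $\Pi'$. By Proposition 4.1, all these remaining points lie in $T^{O(1)}$ charts of dimension $n-1$ and complexity at most $T^c$, with $c\ge1$. Apply the induction hypothesis to each of them, with $T^c$ in place of $T$.

### 5.2. Closed points of $X$

Cover $X$ by finitely many affine open sets $X_0$, each with an étale map
$$\tau_0=(a_1/b,\dots,a_g/b):X_0\to\mathbb A^g.$$
Here $a_i$ and $b$ are forms of the same degree, and $b$ is nowhere zero on $X_0$. Let $U\to X_0$ be the connected finite étale cover defined by $\rho^{-1}(\Gamma_r)$, and let $\tau$ be its composite with $\tau_0$.

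A closed point $x\in X_0$ of degree and height at most $T$ lifts to a point $x'\in U$ of degree and height $O(T)$. Indeed, the coordinates on $U$ are integral over $\mathcal O(X_0)$, and a fixed regular function on $X_0$ takes values of height $O(h(x)+1)$.

Apply §5.1 to the chart $U$. Each resulting chart $\tau^{-1}(W^\flat)$ is finite étale, of bounded degree, over the smooth subvariety $\tau_0^{-1}(W^\flat)\subset X_0$. That subvariety has degree $T^{O(1)}$ by (T1). If $Z$ is the component found for $x'$ and $Z_0$ is its image, then
$$[\Pi_{Z_0}:\Pi_x]\le[\Pi_{Z_0}:\Pi_Z]\,[\Pi_Z:\Pi_{x'}]\le T^{O(1)}.$$
The varieties $Z_0$ form a family $\mathscr Z'_T$. It has the required property for all closed points of degree and height at most $T$.

### 5.3. Arbitrary points

**Lemma 5.1.** *Let $S\subset\mathbb P^\nu_{\mathbb Q}$ be integral and closed, of size at most $T$. Let $P$ be a form over $\mathbb Q$, of degree $e\ge1$, that is not identically zero on $S$. Then $S$ has a closed point $x$ with $P(x)\ne0$, of degree at most $T$ and height $O(T\log(2eT))$.*

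*Proof.* Put $n=\dim S$ and $\delta=\deg S$. Let $\Phi(u_0,\dots,u_n)$ be the normalized Chow form of $S$.

If $n\ge1$, the Chow form of $S\cap\{P=0\}$ has degree at most $e\delta$ in each of its $n$ groups of variables. So it is nonzero at some linear forms $a_1,\dots,a_n$ with integer coefficients in $[0,e\delta]$. If $n=0$, no forms are needed. The set $S\cap\{a_1=\dots=a_n=0\}$ is nonempty and disjoint from $\{P=0\}$, so it is finite. Let $x$ be a point of it.

The form $\Phi(u_0,a_1,\dots,a_n)$ is nonzero, has degree $\delta$, and has height $O(T\log(2eT))$. It is divisible by the linear form $\langle u_0,x\rangle$ and by all its conjugates. Hence $x$ has degree at most $\delta$. Gelfond's inequality for the height of a factor [BG, §1.6] gives the height bound. ∎

Let $\xi\in X$ have size at most $T$, and let $S$ be its closure in $\mathbb P^\nu_{\mathbb Q}$. Put $T'=cT^2$. By (T1), there is a form $P$ of degree $(T')^{O(1)}$ that is nonzero at $\xi$ and vanishes on the following sets:

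* the boundary $\bar X\setminus X$;
* every closure $\bar Z$, for $Z\in\mathscr Z'_{T'}$, that does not contain $S$.

If the constant $c$ is large enough, Lemma 5.1 gives a closed point $x\in S\cap X$ with $P(x)\ne0$, of degree and height at most $T'$.

Choose $Z\in\mathscr Z'_{T'}$ containing $x$, with $[\Pi_Z:\Pi_x]\le T^{O(1)}$. By the choice of $P$, we have $S\subset\bar Z$. So $S\cap Z$ is a nonempty open subset of $S$, and it contains $\xi$.

Let $\tilde S$ be the normalization of $S\cap Z$, and let $\tilde x\in\tilde S$ lie above $x$. A finite linear projection $S\to\mathbb P^{\dim S}$ shows that $[\mathbb Q(\tilde x):\mathbb Q(x)]\le\deg S\le T$. By normality, $\Pi_\xi=\Pi_{\tilde S}$, and this group contains a conjugate of $\Pi_{\tilde x}$. Therefore
$$[\Pi_Z:\Pi_\xi]\le T\,[\Pi_Z:\Pi_x]\le T^{O(1)}.$$
Theorem B holds with $\mathscr Z_T=\mathscr Z'_{T'}$. ∎

## 6. Motivic Galois groups and monodromy

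We use the following facts about Nori motivic local systems, suppressing the shifts in pullback functors.

**(M1)** Parallel transport preserves $G(M,x)$ and $G^\odot(M,x)$. The latter has finite index in the former and contains $G_x$ [Te, §3.1].

**(M2)** The group $H_x$ is normal in $G(M,x)$, and $G(M,x)=H_xG_x$. This is the image in $\mathrm{GL}(V_x)$ of Jacobsen's exact sequence
$$\pi_1^{\rm alg}(X,x)\to\mathcal G_{\rm mot}(X,x)\to\mathcal G_{\rm mot}(\mathbb C)\to1,$$
which is split by $x$. See [Ja, Thm. 7.7], [JT, Thm. 2.24] and [Te, §1.3].

**(M3)** The tensor categories of Nori motivic sheaves and their pullbacks depend only on the underlying schemes, not on a complex embedding. A motivic local system on a generic fibre spreads out over a dense open subset of the base. For each $\ell$ there is an exact tensor realization in lisse $\mathbb Q_\ell$-sheaves. It is compatible with pullback, and over $\mathbb C$ it is identified with $V\otimes\mathbb Q_\ell$. See [IM, §6] and [Tu].

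**(M4)** For a Nori motive $A$ over $K\subset\mathbb C$, the motivic Galois group of $A_{\mathbb C}$ has finite index in that of $A$ [Te, §§1.1, 2.3].

**(M5)** The Hodge realization makes $V$ an admissible graded-polarizable variation of mixed Hodge structure, whose Mumford–Tate groups satisfy $\mathrm{MT}_x\subset G_x$ [Tu]. If such a variation has a lattice and $x$ is Hodge generic, then $H_x^0\subset\mathrm{MT}_x$ [An1, Thm. 1].

Write $x'\preceq x$ if parallel transport along some path from $x'$ to $x$ carries $G_{x'}$ into $G_x$. Let $f:Z\to X$ be a morphism from a smooth connected complex variety. Applying (M1) to $f^*M$ gives
$$z\notin\mathrm{EL}(f^*M)\quad\Longrightarrow\quad f(z')\preceq f(z)\ \text{ for all }z'\in Z(\mathbb C).\tag{5}$$

*Proof of Theorem C.* (1) By (M1), $G^\odot(M,x)$ contains $H_x^0G_x$.

For the converse, put $\Delta=H_x/H_x^0$. Let $A$ be the Artin object attached to the Galois cover defined by $\pi_1(X(\mathbb C),x)\to\Delta$, so that $G(A,x)=\Delta$. Then
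$$G(M\oplus A,x)\subset G(M,x)\times\Delta,$$
and this subgroup surjects onto both factors. The algebraic monodromy group of $M\oplus A$ is the graph of $H_x\to\Delta$. The group of its stalk is $G_x\times1$, because $A_x$ is trivial.

By (M2) for $M\oplus A$, the kernel of $G(M\oplus A,x)\to\Delta$ is $H_x^0G_x\times1$. Hence $H_x^0G_x$ is normal in $G(M,x)$, and every representation of the quotient belongs to $\langle A\rangle^\otimes$. These representations are Artin, so $G^\odot(M,x)\subset H_x^0G_x$. The stated equivalences follow, since a subgroup of full dimension contains $H_x^0$.

(2) The monodromy group of $V$ is finitely generated, and by (M3) it is $\ell$-adically bounded for every $\ell$. So it preserves a lattice. If $x$ is Hodge generic, (M5) gives $H_x^0\subset G_x$, and then $x\notin\mathrm{EL}(M)$ by part (1). This proves the inclusion.

Let $S$ be a maximal irreducible subvariety of $\mathrm{EL}(M)$. Let $S'\supset S$ be closed and irreducible, with the same generic Mumford–Tate group. A Hodge generic point $x$ of $S$ lifts to a Hodge generic point of a resolution of $S'$. By what we just proved, that lift is not exceptional for the pullback of $M$.

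By (5), every $x'\in S'(\mathbb C)$ satisfies $\dim G_{x'}\le\dim G_x<\dim G(M,x)$. Thus $S'(\mathbb C)\subset\mathrm{EL}(M)$, and so $S'=S$. ∎

## 7. Proof of Theorem A

Call $\mathcal L\subset X(\mathbb C)$ a *degeneracy locus* of $M$ if it is stable under $\mathrm{Aut}(\mathbb C/k)$ and if $x'\preceq x\in\mathcal L$ implies $x'\in\mathcal L$.

All the loci in Theorem A are of this kind. By (M3), conjugate stalks correspond under a tensor autoequivalence of Nori motives over $\mathbb C$. Such an equivalence preserves dimensions of Tannaka groups, splittings, and dimensions of spaces of invariants. The condition on $\preceq$ is checked as follows.

* By Theorem C, $\mathrm{EL}(M)$ is the locus where $\dim G_x<\dim G(M,x)$.
* A sequence $0\to M'\to M\to M''\to0$ splits at $x$ exactly when $V_x\to V''_x$ has a $G_x$-equivariant section. Such a section can be transported to any $x'\preceq x$. The weight-splitting locus is a finite intersection of these loci [Te, §4.3].
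* For a smooth projective family $p$, take $M=R^2p_*\mathbb Q(1)$. Divisor classes are $G_x$-invariant, and $G_x$-invariant classes are Hodge classes. By the Lefschetz $(1,1)$ theorem, the Picard number at $x$ equals $\dim V_x^{G_x}$.

We prove statements 1 and 2 for an arbitrary degeneracy locus $\mathcal L$.

Shrink $\mathcal B$ so that $\mathcal X$ is smooth and the $\ell$-adic realization of $M$ extends to a lisse sheaf on $\mathcal X$. This does not change sizes. Choose a lattice in this sheaf and apply Theorem B to $\mathcal X$. For $\mathcal Z\in\mathscr Z_T$, the generic fibre $Z=\mathcal Z\cap X$ is empty or is a smooth irreducible $k$-variety. Inside $\mathbb P^\nu_k$ we have $Z=X\cap(\mathcal Z\times_{\mathbb Q}k)$. By (T1), the varieties $Z$ have total degree $T^{O(1)}$.

Let $x\in X(\mathbb C)$ have size at most $T$, and let $\xi$ be the underlying point of $\mathcal X$. Choose $\mathcal Z\in\mathscr Z_T$ containing $\xi$ such that $\Pi_\xi$ has finite index in $\Pi_{\mathcal Z}$. Let $Z'$ be the connected component of $Z_{\mathbb C}$ through $x$.

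**Claim.** *The point $x$ is not exceptional for $M|_{Z'}$.*

The absolute Galois group of the residue field of $\xi$ acts on the $\ell$-adic realization by tensor automorphisms. So $\Pi_\xi$ lies in the $\mathbb Q_\ell$-points of the motivic Galois group of $M_\xi$. By (M4), a subgroup of finite index in $\Pi_\xi$, and hence in $\Pi_{\mathcal Z}$, lies in $G_x(\mathbb Q_\ell)$.

The topological monodromy group of $Z'$ is contained in $\Pi_{\mathcal Z}$. So a subgroup of finite index in it lies in $G_x$, and $G_x$ contains the connected algebraic monodromy group of $Z'$. The claim follows from Theorem C(1).

There are $T^{O(1)}$ possible varieties $Z'$. By (M1), two points that are non-exceptional for the same $M|_{Z'}$ have groups related by parallel transport. This proves statement 3.

Now suppose that $x\in\mathcal L$. Resolve the closure of $Z'$ in $X_{\mathbb C}$ by a morphism that is an isomorphism over $Z'$. The resolution has the same monodromy group as $Z'$, so $x$ is non-exceptional on it by Theorem C(1). By (5), the whole closure of $Z'$ lies in $\mathcal L$. The group $\mathrm{Aut}(\mathbb C/k)$ permutes the components of $Z_{\mathbb C}$ transitively, so $\bar Z(\mathbb C)\subset\mathcal L$, where $\bar Z$ is the closure of $Z$ in $X$.

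Define $E_T$ as the union of those $\bar Z$ for which $\bar Z(\mathbb C)\subset\mathcal L$. It has degree $T^{O(1)}$ and contains every point of $\mathcal L$ of size at most $T$.

Let $S\subset\mathcal L$ be an irreducible subvariety of size at most $T$. Since $k$ is countable, a very general point of $S$ has the same $k$-Zariski closure as $S$, and hence the same size. That point lies in $E_T$, so $S\subset(E_T)_{\mathbb C}$. If $S$ is maximal, it is a component of $(E_T)_{\mathbb C}$. This proves statements 1 and 2.

Finally, let $x$ lie above the generic point $\xi$ of $X$. Then $\Pi_\xi=\Pi_{\mathcal X}$, and the proof of the claim shows that $x\notin\mathrm{EL}(M)$. So $E_T\ne X$ when $\mathcal L=\mathrm{EL}(M)$. ∎

**Example 7.1.** Take $X=\mathbb G_m$ over $\mathbb Q$ and distinct primes $p_1,\dots,p_s$. Let $\mathcal K(a)$ denote the Kummer motive of $a$, and put
$$M=\mathcal K(t)\oplus\mathcal K(p_1)\oplus\dots\oplus\mathcal K(p_s).$$
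The group $H_x^0\cong\mathbb G_a$ acts trivially on the constant summands. If $x=\prod p_i^{a_i}$ with $a_i\in\mathbb Z$, then $\mathcal K(x)$ is an integer combination of the extensions $\mathcal K(p_i)$. So $G_x$ acts faithfully on the sum of the constant summands, and it cannot contain $H_x^0$.

Thus there are $\gg T^s$ exceptional rational points of size at most $T$. No bound slower than polynomial holds in general, and no exponent works for all $M$ on a given $X$.

## 8. Proof of Theorem D

Consider the finite étale cover of $\mathscr X$ defined by $\rho^{-1}(\Gamma_r)$. By the Hermite–Minkowski theorem, its fibres over all points of $\mathscr X(\mathcal O)$ split over one finite extension $k'/k$. Let $\Lambda$ be the Galois group of the maximal pro-$\ell$ extension of $k'$ unramified outside $S$ and the infinite places. By the same theorem, $\Lambda$ has finitely many open subgroups of index $\ell$. So it is topologically generated by a finite number $e$ of elements.

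Take $X_0$ as in §5.2. Now let $U$ run through the connected components of the base change to $k'$ of the cover used there. The integral points in $X_0$ of height at most $T$ lift to a set $\Xi$ of $k'$-points of these $U$, of height $O(T)$. We use the homomorphism
$$(\rho,\mathrm{pr}):\pi_1(U)\to\Gamma_r\times\Lambda,$$
and the groups $\Pi$ now refer to it. For $x\in\Xi$, the Galois representation at $x$ has pro-$\ell$ image and is unramified outside $S$. Hence $\Pi_x\to\Lambda$ is an isomorphism.

We repeat the induction of §5.1, after enlarging $T$ by a constant factor. Let $Z$ be a component of a chart of complexity at most $T$, and suppose that $Z$ contains a point $x\in\Xi$. Then $Z$ is geometrically connected over $k'$, and
$$\Pi_Z=\Delta\rtimes\Pi_x,$$
where $\Delta$ is its geometric monodromy group. If $\Delta$ is finite, we keep $Z$. This is always the case in dimension $0$.

Suppose that $\Delta$ is infinite, and take $m$ as in Proposition 4.1. Since $\Pi_Z$ is pro-$\ell$, there is an open subgroup $\Delta'\subset\Delta$ of index $m$ that is normal in $\Pi_Z$. For every $x\in\Xi\cap Z$, the subgroup $\Delta'\Pi_x$ is open of index $m$ in $\Pi_Z$. It is determined by a continuous homomorphic section of $\Pi_Z/\Delta'\to\Lambda$, and there are at most $m^e=T^{O(1)}$ such sections. By Proposition 4.1, $\Xi\cap Z$ is covered by $T^{O(1)}$ charts of smaller dimension and complexity $T^{O(1)}$.

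After at most $\dim X$ steps, $\Xi$ is covered by components with finite geometric monodromy, taken from $T^{O(1)}$ charts of complexity $T^{O(1)}$. As in §5.2, these are finite étale over smooth connected subvarieties of $X$ of total degree $T^{O(1)}$. Each of those subvarieties contains a $k$-point, so it is geometrically connected, and its geometric monodromy is finite. ∎
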